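\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Negative energy blow up for Benjamin-Ono type equations]{Blow up of negative energy solutions of Benjamin-Ono type equations with a steep convex flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a blow up criterion of Glassey type for
\[
u_t+(f(u)-D^\alpha u)_x=0,\qquad 0<\alpha\le 2,
\]
with a convex flux $f$: every solution of mass $M$ and sufficiently negative energy $E$ breaks down by the time $4M^2/|E|$. The data may have any size. No decay, symmetry or proximity to a solitary wave is assumed, and weak solutions are covered.

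The criterion holds for every dispersion, including that of the Benjamin-Ono equation, if $f$ has a non-integrable singularity at a finite amplitude. For $\alpha>1$, it also holds for smooth fluxes growing somewhat faster than polynomials. For even powers $f(u)=u^p$, we do not obtain blow up, but only a large finite growth of all negative energy solutions when $p$ is large.

The proof uses a cubic interaction functional that is bounded by the mass and whose variation under the nonlocal dispersion admits a one-sided estimate without error terms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
We study the equation
\begin{equation}\label{eq}
u_t+\big(f(u)-D^\alpha u\big)_x=0,\qquad t\ge0,\ x\in\R,
\end{equation}
where $u$ is real-valued, $0<\alpha\le2$, and $D^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. The values $\alpha=1$ and $\alpha=2$ give the generalized Benjamin-Ono and Korteweg-de Vries equations. Throughout the paper,
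\begin{equation}\label{convex}
f\in C^\infty((-\infty,b)),\quad b\in\{1,+\infty\},\quad f\text{ is convex},\quad f(0)=f'(0)=0 .
\end{equation}
With $F(u)=\int_0^uf$, the mass and the energy are
\[
M(u)=\int u^2,\qquad E(u)=\frac12\int|D^{\frac\alpha2}u|^2-\int F(u).
\]

For the critical and supercritical nonlinear Schr\"odinger equations, the Virial identity turns negative energy into blow up, for finite variance data of any size \cite{Gl}. For \eqref{eq}, the corresponding identity only says that the center of mass moves to the right, and this is no obstruction to global existence. Our purpose is to provide a substitute. We state it for weak solutions, in order to distinguish the breakdown from a mere loss of high regularity.

\begin{definition}\label{def}
A \emph{weak solution} on $[0,T]$ is a distributional solution
\[
u\in L^\infty(0,T;H^{\frac\alpha2})\cap L^2(0,T;H^{\frac12})
\]
of \eqref{eq} with the following two properties. It is weakly continuous from $[0,T]$ to $L^2$. Its values lie in a closed interval $I\subset(-\infty,b)$ which contains $0$, is bounded from above, and on which $f$ is Lipschitz. An \emph{energy solution} is a weak solution such that $E(u(t))\le E(u(0))$ on $[0,T]$.
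\end{definition}

The $H^{\frac12}$ condition is redundant when $\alpha\ge1$. Any solution in $C([0,T];H^3)$ with values in $(-\infty,b)$ conserves $E$ and is an energy solution. Thus our bounds apply to the lifespan of the smooth solutions given by the classical local theory \cite{ABFS,Ka}. We write $M_0=M(u(0))$ and $E_0=E(u(0))$.

The first result concerns fluxes that become singular at a finite amplitude, such as
\begin{equation}\label{examples}
f(u)=(1-u)^{-k}-1-ku,\qquad k\ge1 .
\end{equation}
In the unknown $1-u$ and in a moving frame, these are the pure powers with negative exponent. For $k=1$ and $\alpha=1$, the equation reads $u_t+\big(\frac{u^2}{1-u}-D^1u\big)_x=0$. It reduces to the Benjamin-Ono equation at small amplitude.

\begin{theorem}\label{th1}
Let $0<\alpha\le2$ and $b=1$, and assume that $F(u)\to+\infty$ as $u\uparrow1$. There exists $C_\star>0$, depending only on $f$, such that any energy solution on $[0,T]$ with $E_0<-C_\star M_0$ satisfies
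\begin{equation}\label{life}
T\le \frac{4M_0^2}{|E_0|}\qquad\text{and}\qquad \int_0^T\|D^{\frac\alpha2}u(t)\|_{L^2}^2\,dt\le 8M_0^2 .
\end{equation}
\end{theorem}

The second result concerns fluxes defined on the whole line. For large $u$, let $p(u)=uf(u)/F(u)$ be the local exponent of $F$.

\begin{theorem}\label{th2}
Let $1<\alpha\le2$ and $b=+\infty$. Assume that, for large $u$, $F$ is positive and $p$ is nondecreasing, and that
\begin{equation}\label{steep}
\lim_{u\to+\infty}\frac{p(u)\ln p(u)}{\ln F(u)}=+\infty .
\end{equation}
For every $m>0$, there exists $E_\star>0$ such that any energy solution on $[0,T]$ with $M_0\le m$ and $E_0<-E_\star$ satisfies \eqref{life}.
\end{theorem}

The assumptions hold for $f(u)=e^u-1-u$. They also hold when, for large $u$, $F(u)=\exp(u^\beta)$ with $\beta>0$, or $F(u)=\exp\exp((\ln u)^\beta)$ with $\beta>\frac12$.

Both energy conditions are met by smooth compactly supported data. Let $\chi\in C_c^\infty$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For Theorem~\ref{th1}, take $a\chi(x/L)$, with $a$ close to $1$ and then $L$ large. For Theorem~\ref{th2}, take $a\chi(a^2x)$ with $a$ large. Its mass does not depend on $a$, and its energy tends to $-\infty$ because $F$ grows faster than any power.

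When $\alpha>1$, the breakdown is a blow up of the amplitude.

\begin{proposition}\label{pr:cont}
Let $1<\alpha\le2$, and let $u_0\in H^{\frac\alpha2}$, with $\sup u_0<b$, satisfy the assumptions of Theorem~\ref{th1} or of Theorem~\ref{th2}. Then there is an energy solution with data $u_0$. Every such solution extends to an interval $[0,T^\star)$, with $T^\star\le4M_0^2/|E_0|$, as an energy solution on each compact subinterval, in such a way that
\[
\limsup_{t\uparrow T^\star}\ \sup_{x\in\R}u(t,x)=b .
\]
If $b=+\infty$, then also $\limsup_{t\uparrow T^\star}\|D^{\frac\alpha2}u(t)\|_{L^2}=+\infty$.
\end{proposition}

Positive powers do not satisfy \eqref{steep}. For them, the method gives the following.

\begin{theorem}\label{th3}
Let $0<\alpha\le2$ and $f(u)=u^p$, where $p\ge4$ is an even integer. Let $u$ be an energy solution on $[0,T]$ with $E_0<0$, and set
\[
h(t)=\Big(\frac1{M_0}\int u_+^{p+1}(t)\Big)^{\frac1{p-1}},\qquad h_0=\Big(\frac{(p+1)|E_0|}{M_0}\Big)^{\frac1{p-1}}\le h(t).
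\]
\begin{itemize}
\item[(i)] \emph{Growth of the amplitude.} If $0<\delta<1$ and $T>5M_0^2/(\delta^2h_0^2|E_0|)$, then, for some $t\in[0,T]$,
\begin{equation}\label{ampl}
\operatorname*{ess\,sup}_{x\in\R}u(t,x)>(1-\delta)\,\frac{p-1}{2(1+\alpha)}\,h(t).
\end{equation}
\item[(ii)] \emph{Growth of the potential energy.} If $\alpha>1$, there exists $c=c(\alpha)>0$ such that, if $cp\ge1$, $M_0=1$ and $T>20/(h_0^2|E_0|)$, then
\[
\sup_{t\in[0,T]}\int u_+^{p+1}(t)\ge (cp)^{(\alpha-1)p}.
\]
\end{itemize}
\end{theorem}

For a long plateau of height $1$, the number $h_0$ is close to $1$. Hence (i) describes an actual amplification as soon as $p>3+2\alpha$. In (ii), the condition $M_0=1$ is a normalization by scaling, and the lower bound does not depend on the size of $|E_0|$.

\subsection{Comments and references}
The main question in this direction is whether negative energy forces blow up, for data of any size, when $f$ is a critical or supercritical power. \emph{This paper does not settle that question.} The growth in Theorem~\ref{th3} is finite. Moreover, convexity is essential to the argument, so that nothing is claimed for odd fluxes, and in particular for the modified Benjamin-Ono equation.

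\medskip

The published blow up results for \eqref{eq} with $\alpha\ge1$ that we know of are perturbative. For the critical (gKdV) equation, negative energy solutions with mass close to that of the ground state were treated by Merle \cite{Me}, Martel and Merle \cite{MM}, and Martel, Merle and Rapha\"el \cite{MMR}. Kenig, Martel and Robbiano \cite{KMR} considered critical equations with $\alpha$ close to $2$. Martel and Pilod \cite{MP} constructed a minimal mass blow up solution of the modified Benjamin-Ono equation. They identify the lack of a Virial-type functional as a main obstacle to going further, and this was the starting point of the present work. For slightly supercritical (gKdV) equations, self-similar blow up is due to Koch \cite{Ko} and Lan \cite{La}.

Far from solitary waves, the evidence for blow up is numerical \cite{BK,KP,KS}. Freire and Mu\~noz \cite{FM} use Virial estimates to describe large supercritical solutions in the regions free of solitons. Theorems~\ref{th1} and~\ref{th2} involve neither a ground state nor spectral information, at the price of a steeper flux.

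\medskip

Functionals that couple two conservation laws are classical. For (gKdV), Tao \cite{Tao} compared the centers of mass and energy in the defocusing case. Nonlinear versions of this comparison have recently given scattering below the critical mass; see Zhang, Liu and Li \cite{ZLL} and Wang \cite{Wa}.

We couple instead the densities $u$ and $u^2$. This is the interaction functional of Varadhan for scalar conservation laws, see Tartar \cite{Tar} and Golse and Perthame \cite{GP}. It is also an integrated third order structure function, as used by Goldman, Josien and Otto \cite{GJO} for the Burgers and Kuramoto-Sivashinsky equations. The computation of the nonlinear term below belongs to that theory, and the regularization argument follows Constantin, E and Titi \cite{CET}. What we add is the one-sided estimate of the dispersive term in Lemma~\ref{le:disp}, and its combination with the sign of the energy.

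\subsection{Notation}
Let $u_+=\max(u,0)$ and
\[
g(u)=uf(u)-2F(u),\qquad q(u)=2uf(u)-2F(u)=2g(u)+2F(u).
\]
By \eqref{convex}, we have $f\ge0$ and $g'=uf'-f\ge0$. Therefore
\begin{equation}\label{signs}
uF(u)\ge0,\qquad ug(u)\ge0,\qquad u\mapsto F(u)/u^2\ \text{ is nondecreasing on }(0,b).
\end{equation}
For a weak solution, we set
\[
K(t)=\int|D^{\frac\alpha2}u(t)|^2,\qquad N(t)=\int F(u_+(t)),\qquad H(t)=\operatorname*{ess\,sup}_{x\in\R}u(t,x)\ge0 .
\]
When $1<\alpha\le2$, we put $\sigma=\frac1{\alpha-1}$ and fix $C_\alpha\ge1$ such that
\begin{equation}\label{holder}
|v(x)-v(y)|\le C_\alpha\|D^{\frac\alpha2}v\|_{L^2}\,|x-y|^{\frac1{2\sigma}}\qquad\text{for all }v\in H^{\frac\alpha2}.
\end{equation}

\subsection{Outline of the proof}
In Sect.~\ref{S2}, we introduce a cubic functional $J$ which is bounded by the mass. It measures how much the solution leans to the right. Up to small errors, the flux increases $J$ at least at the rate $\int ug(u)$, and the dispersion decreases it at most at the rate $(1+\alpha)HK$.

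In Sect.~\ref{S3}, we compare these two rates. Negative energy gives $K\le2N$, so that the issue is to control the maximum $H$ by the amplitude at which the potential energy is concentrated. This is immediate when $b=1$. When $\alpha>1$, it follows from \eqref{holder}, \eqref{steep} and the conservation of the mass. In Sect.~\ref{S4}, we prove Proposition~\ref{pr:cont} by compactness.

\section{The interaction functional}\label{S2}

\subsection{Definition and bounds}
For $\ell>0$, let
\[
\phi(x)=\tfrac12\operatorname{sgn}(x)\,e^{-|x|/\ell},\qquad k(x)=\tfrac1{2\ell}\,e^{-|x|/\ell}.
\]
Then $\phi'=\delta_0-k$, $\|k\|_{L^1}=1$, $\|\phi\|_{L^2}=\frac12\ell^{\frac12}$ and $\|k\|_{L^2}=\frac12\ell^{-\frac12}$. For $v\in L^2$, define
\[
\Phi=\phi*v,\qquad J(v)=\int\Phi\,v^2 ,\qquad\text{so that}\quad\Phi_x=v-k*v .
\]
For $v\in L^2\cap L^3$, expanding the cube shows that
\[
J(v)=-\frac16\int_0^\infty e^{-z/\ell}\int\big(v(x+z)-v(x)\big)^3dx\,dz .
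\]
Given $M_0>0$ and $\varepsilon>0$, we choose $\ell=M_0/(4\varepsilon^2)$. If $M(v)\le M_0$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{bounds}
\|k*v\|_{L^\infty}\le\varepsilon,\qquad \|\Phi\|_{L^\infty}\le\frac{M_0}{4\varepsilon},\qquad |J(v)|\le\frac{M_0^2}{4\varepsilon}.
\end{equation}
The map $J$ is a continuous cubic form on $L^2$, with differential
\[
J'(v)w=2\int v\Phi w+\int v^2(\phi*w).
\]
In particular, for $v,G\in H^1$,
\begin{equation}\label{dJ}
J'(v)(-G_x)=\int G\,\big(2v_x\Phi+2v\Phi_x-v^2+k*v^2\big).
\end{equation}

\subsection{The dispersive term}
A weighted mass estimate for a nonlocal dispersion usually produces a commutator error. Here the weight $\Phi$ evolves with the solution, and its variation cancels this error exactly.

\begin{lemma}\label{le:disp}
Let $0<\alpha\le2$ and $v\in H^3$. Then
\begin{equation}\label{disp}
J'(v)\big(\partial_xD^\alpha v\big)\ge-(1+\alpha)\Big(\sup_\R\Phi_x\Big)\int|D^{\frac\alpha2}v|^2 .
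\end{equation}
\end{lemma}

\begin{proof}
Note that $\sup\Phi_x\ge0$, since $\Phi_x$ tends to $0$ at infinity. If $\alpha=2$, integration by parts gives
\[
-2\int v\Phi v_{xxx}=-3\int\Phi_xv_x^2+\int\Phi_{xxx}v^2,\qquad -\int v^2(\phi*v_{xxx})=-\int\Phi_{xxx}v^2 .
\]
The sum is $-3\int\Phi_xv_x^2$, which proves \eqref{disp}.

Now let $0<\alpha<2$, and let $c_\alpha>0$ be such that $|\xi|^\alpha=c_\alpha\int(1-\cos\xi z)|z|^{-1-\alpha}dz$. For $r>0$, set
\[
\nu(z)=c_\alpha(z^2+r^2)^{-\frac{1+\alpha}2},\qquad a=\int\nu,\qquad A_rv=av-\nu*v .
\]
The symbol of $A_r$ is nonnegative and increases to $|\xi|^\alpha$ as $r\downarrow0$. Moreover,
\begin{equation}\label{nu}
0\le-z\nu'(z)\le(1+\alpha)\nu(z).
\end{equation}
The kernel $W(x,y)=(\Phi(x)-\Phi(y))\,\nu'(x-y)$ is symmetric. Since $\nu'$ is odd, symmetrization gives
\[
2\int v\Phi\,\partial_xA_rv=-a\int\Phi_xv^2-\iint W(x,y)\,v(x)v(y)\,dx\,dy .
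\]
Since $\int\nu'=0$, we also have
\[
\int v^2\,(\phi*\partial_xA_rv)=\int v^2A_r\Phi_x=a\int\Phi_xv^2+\iint W(x,y)\,v^2(x)\,dx\,dy .
\]
Adding these identities, we obtain
\[
J'(v)(\partial_xA_rv)=\frac12\iint W(x,y)\big(v(x)-v(y)\big)^2dx\,dy .
\]
By \eqref{nu},
\[
W(x,y)=\frac{\Phi(x)-\Phi(y)}{x-y}\,(x-y)\nu'(x-y)\ge-(1+\alpha)\big(\sup\Phi_x\big)\,\nu(x-y).
\]
Furthermore,
\[
\frac12\iint\nu(x-y)\big(v(x)-v(y)\big)^2dx\,dy=\int vA_rv\le\int|D^{\frac\alpha2}v|^2 .
\]
Since $\partial_xA_rv\to\partial_xD^\alpha v$ in $L^2$ as $r\downarrow0$, estimate \eqref{disp} follows.
\end{proof}

\subsection{Virial-type estimate}

\begin{proposition}\label{pr:virial}
Let $u$ be a weak solution on $[0,T]$.
\begin{itemize}
\item[(i)] \emph{Mass.} $M(u(t))=M_0$ on $[0,T]$, and $u\in C([0,T];L^2)$. This only requires $f$ to be Lipschitz on $I$, with $f(0)=0$.
\item[(ii)] \emph{Virial inequality.} For every $\varepsilon>0$,
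\begin{equation}\label{virial}
\int_0^T\Big[\int ug(u)-\varepsilon\int|q(u)|-(1+\alpha)(H+\varepsilon)K\Big]dt\le\frac{M_0^2}{2\varepsilon}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $\eta\ge0$ be a smooth function supported in $[-1,1]$, with $\int\eta=1$. For $r>0$, set $\eta_r=r^{-1}\eta(\cdot/r)$ and $v=\eta_r*u$. Then $v$ takes its values in $I$ and is Lipschitz in time with values in every $H^s$. It solves
\begin{equation}\label{eqv}
v_t=\partial_xD^\alpha v-\big(f(v)\big)_x-R_x,\qquad R=\eta_r*f(u)-f(v).
\end{equation}
Let $\omega_r(t)=\sup_{|y|\le r}\|u(t,\cdot-y)-u(t)\|_{L^2}$. Since $f$ is Lipschitz on $I$ and $\int\eta'=0$,
\[
\|R\|_{L^2}\le C\omega_r,\qquad\|v_x\|_{L^2}\le Cr^{-1}\omega_r .
\]
By Plancherel's theorem,
\[
r^{-1}\omega_r^2\le\int\min(r\xi^2,4r^{-1})\,|\widehat u|^2\,d\xi,\qquad\text{and}\qquad\min(r\xi^2,4r^{-1})\le2|\xi| .
\]
As $u\in L^2(0,T;H^{\frac12})$, dominated convergence yields
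\begin{equation}\label{comm}
\int_0^T\Big(\|R\|_{L^2}\|v_x\|_{L^2}+\|R\|_{L^2}^2\Big)dt\to0\qquad\text{as }r\downarrow0 .
\end{equation}

(i) By \eqref{eqv}, $\frac d{dt}\int v^2=2\int Rv_x$. Since $v(t)\to u(t)$ in $L^2$ for every $t$, \eqref{comm} shows that the mass is constant. Strong continuity then follows from weak continuity.

\smallskip

(ii) We may assume that $M_0>0$, and we choose $\ell$ as in \eqref{bounds}. By \eqref{eqv}, $\frac d{dt}J(v)=j_1+j_2+j_3$, where
\[
j_1=J'(v)(\partial_xD^\alpha v),\qquad j_2=J'(v)\big(-(f(v))_x\big),\qquad j_3=J'(v)(-R_x).
\]

\emph{Estimate for $j_1$.} We have $\Phi_x=v-k*v\le H+\varepsilon$ and $\int|D^{\frac\alpha2}v|^2\le K$. Thus Lemma~\ref{le:disp} gives
\[
j_1\ge-(1+\alpha)(H+\varepsilon)K .
\]

\emph{Estimate for $j_2$.} We use \eqref{dJ} and the identity $\int f(v)v_x\Phi=-\int F(v)\Phi_x$, and find
\[
j_2=\int q(v)(v-k*v)-\int f(v)(v^2-k*v^2).
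\]
The inequality $\|u\|_{L^4}^4\le C\|u\|_{L^2}^2\|D^{\frac12}u\|_{L^2}^2$ shows that $u\in L^4((0,T)\times\R)$. Hence $v\to u$ in $L^2\cap L^4$ of this strip. Since $f'$ and $q'(u)/u=2f'(u)$ are bounded on $I$, the functions $f(v)$, $q(v)$ and $v^2$ converge in $L^2$ of the strip to $f(u)$, $q(u)$ and $u^2$. Now $uq-u^2f=ug$ and $f\ge0$. Therefore, by \eqref{bounds},
\begin{align*}
\lim_{r\downarrow0}\int_0^Tj_2\,dt&=\int_0^T\!\!\int\Big(ug(u)-q(u)\,(k*u)+f(u)\,(k*u^2)\Big)\\
&\ge\int_0^T\!\!\int\big(ug(u)-\varepsilon|q(u)|\big).
\end{align*}

\emph{Estimate for $j_3$.} By \eqref{dJ},
\[
|j_3|\le\|R\|_{L^2}\big(2\|\Phi\|_{L^\infty}\|v_x\|_{L^2}+6\|u\|_{L^4}^2\big).
\]
Thus $\int_0^T|j_3|\,dt\to0$, by \eqref{bounds} and \eqref{comm}.

\smallskip

Finally, $J(v(T))-J(v(0))\le M_0^2/(2\varepsilon)$ by \eqref{bounds}. Letting $r\downarrow0$ proves \eqref{virial}.
\end{proof}

\section{Control of the amplitude}\label{S3}

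In this section, $u$ is an energy solution on $[0,T]$ with $E_0<0$.

\subsection{Consequences of negative energy}
By \eqref{signs}, the energy inequality reads
\[
\frac12K+\int_{u<0}|F(u)|+|E_0|\le N .
\]
In particular,
\begin{equation}\label{neg}
K\le2N,\qquad\int|F(u)|\le2N,\qquad|E_0|\le N .
\end{equation}

\begin{lemma}\label{le:main}
There exists $C_0\ge0$, depending only on $f$, with the following property. If, for all $t\in[0,T]$,
\begin{equation}\label{goal}
\frac12\int ug(u)\ge(6H+3)N+C_0M_0,
\end{equation}
then \eqref{life} holds.
\end{lemma}

\begin{proof}
Choose $C_0$ such that $|g(u)|\le4C_0u^2$ for $|u|\le\frac12$. By \eqref{signs}, we then have $|g(u)|\le4C_0u^2+2ug(u)$ for all $u<b$. Since $q=2g+2F$, it follows from \eqref{neg} that
\[
\int|q(u)|\le4\int ug(u)+8C_0M_0+4N .
\]
Take $\varepsilon=\frac18$ in \eqref{virial}. As $(1+\alpha)K\le6N$, the integrand in time is at least
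\[
\frac12\int ug(u)-C_0M_0-\frac12N-6\Big(H+\frac18\Big)N\ge N .
\]
Hence $\int_0^TN\,dt\le4M_0^2$. Both estimates in \eqref{life} now follow from \eqref{neg}.
\end{proof}

\subsection{Singular fluxes}

\begin{proof}[Proof of Theorem~\ref{th1}]
Since $f$ is nondecreasing on $(0,1)$, we have $F(u)\le F(a)+(1-a)f(u)$ for $0<a<u<1$. As $F(u)\to+\infty$, this gives $\liminf_{u\uparrow1}f/F\ge(1-a)^{-1}$ for every $a\in(0,1)$. Therefore
\[
\frac{ug(u)}{F(u)}=u^2\frac{f(u)}{F(u)}-2u\to+\infty\qquad\text{as }u\uparrow1 .
\]
Fix $a\in(0,1)$ such that $ug\ge20F$ on $[a,1)$, and set $C_1=F(a)/a^2$. By \eqref{signs},
\[
\frac12\int ug(u)\ge10\int_{u\ge a}F(u)\ge10N-10C_1M_0 .
\]
Let $C_\star=10C_1+C_0+1$. If $E_0<-C_\star M_0$, then $N\ge C_\star M_0$ by \eqref{neg}, and the right-hand side is at least $9N+C_0M_0$. Since $H\le1$, this is \eqref{goal}.
\end{proof}

\subsection{Steep fluxes}

\begin{proof}[Proof of Theorem~\ref{th2}]
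By \eqref{signs}, $F(u)\to+\infty$ as $u\to+\infty$. Thus \eqref{steep} implies that $p(u)\to+\infty$, and then $F(u)/u^2\to+\infty$. Also, $F(u)/u^2\to0$ as $u\to0$. Fix $t\in[0,T]$, and choose $h>0$ such that
\begin{equation}\label{defh}
\frac{F(h)}{h^2}=\frac{N}{2m}.
\end{equation}
Since $N\ge E_\star$, we can make $h$ as large as we wish, uniformly in $u$ and $t$, by the choice of $E_\star$.

\emph{Lower bound for the flux term.} By \eqref{signs} and \eqref{defh},
\[
\int_{0<u<h}F(u)\le\frac{F(h)}{h^2}M_0\le\frac N2 .
\]
Since $ug(u)=u(p(u)-2)F(u)$ and $p$ is nondecreasing on $[h,+\infty)$, we obtain
\begin{equation}\label{lower}
\frac12\int ug(u)\ge\frac14\,h\,\big(p(h)-2\big)\,N .
\end{equation}

\emph{Upper bound for the maximum.} We claim that
\begin{equation}\label{upper}
H\le1+h\sqrt{p(h)} .
\end{equation}
We may assume that $H-1\ge h$. By \eqref{holder}, $u(t)\ge H-1$ on an interval of length $(C_\alpha^2K)^{-\sigma}$. Using \eqref{neg}, and then \eqref{defh} with $h^2\ge4C_\alpha^2m$, we get
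\[
F(H-1)\le N\,(2C_\alpha^2N)^\sigma\le F(h)^{1+\sigma}.
\]
On the other hand, $(\ln F)'(u)=p(u)/u\ge p(h)/u$ for $u\ge h$, so that
\[
F(H-1)\ge F(h)\Big(\frac{H-1}h\Big)^{p(h)} .
\]
Combining the two estimates and using \eqref{steep}, we find, for $h$ large,
\[
\ln\frac{H-1}h\le\sigma\,\frac{\ln F(h)}{p(h)}\le\frac12\ln p(h).
\]
This proves \eqref{upper}.

\smallskip

For $E_\star$ large, we have $\frac14h(p(h)-2)\ge6h\sqrt{p(h)}+10$ and $N\ge C_0m$. Then \eqref{lower} and \eqref{upper} imply \eqref{goal}, and Lemma~\ref{le:main} applies.
\end{proof}

\subsection{Even powers}

\begin{proof}[Proof of Theorem~\ref{th3}]
Here $g=(p-1)F$ and $q=2pF$. Set $P=\int u_+^{p+1}=(p+1)N$. The inequality $h(t)\ge h_0$ follows from \eqref{neg}.

(i) H\"older's inequality gives $P\le M_0^{\frac1p}\big(\int u_+^{p+2}\big)^{\frac{p-1}p}$, that is, $\int u_+^{p+2}\ge hP$. Hence
\[
\int ug(u)\ge(p-1)hN .
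\]
By \eqref{neg}, the integrand in \eqref{virial} is at least
\[
\big[(p-1)h-2(1+\alpha)H-(4p+6)\varepsilon\big]N .
\]
Suppose that \eqref{ampl} fails for all $t\in[0,T]$, and take $\varepsilon=\delta(p-1)h_0/(8p+12)$. The integrand is then at least $\frac12\delta(p-1)h_0|E_0|$. Therefore
\[
T\le\frac{8p+12}{(p-1)^2}\,\frac{M_0^2}{\delta^2h_0^2|E_0|}\le\frac{5M_0^2}{\delta^2h_0^2|E_0|},
\]
which contradicts the assumption on $T$.

\smallskip

(ii) Let $c=(32C_\alpha)^{-1}$, so that $cp\ge1$ implies $p\ge32$. By (i) with $\delta=\frac12$, there is a time at which $H\ge\frac{p-1}{12}h\ge\frac p{16}h$. At that time, by \eqref{holder}, $u\ge H/2$ on an interval of length $\big(H/(2C_\alpha K^{\frac12})\big)^{2\sigma}$. Since $K\le2N\le P$, it follows that
\[
(H/2)^{p+1+2\sigma}\le C_\alpha^{2\sigma}P^{1+\sigma}.
\]
As $h=P^{\frac1{p-1}}$, this gives $H\le2C_\alpha\,h\,P^\mu$, where
\[
\mu=\frac{1+\sigma}{p+1+2\sigma}-\frac1{p-1}=\frac{\sigma(p-1-2\alpha)}{(p-1)(p+1+2\sigma)}\in\Big(0,\frac\sigma p\Big).
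\]
Thus $P^\mu\ge cp\ge1$, and $P\ge(cp)^{p/\sigma}=(cp)^{(\alpha-1)p}$.
\end{proof}

\section{Compactness arguments}\label{S4}

In this section, $1<\alpha\le2$. We first construct global solutions for a truncated flux.

\begin{lemma}\label{le:exist}
Let $\widetilde f$ be Lipschitz on $\R$, with $\widetilde f(0)=0$, and let $\widetilde E$ be the corresponding energy. For every $w_0\in H^{\frac\alpha2}$, equation \eqref{eq} with flux $\widetilde f$ has a solution
\[
w\in L^\infty(0,\infty;H^{\frac\alpha2})\cap C([0,\infty);L^2\cap L^\infty)
\]
such that $w(0)=w_0$ and $\widetilde E(w(t))\le\widetilde E(w_0)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $\Pi_n$ be the projection onto the frequencies $|\xi|\le n$. The problem
\[
\partial_tw_n+\partial_x\Pi_n\big(\widetilde f(w_n)-D^\alpha w_n\big)=0,\qquad w_n(0)=\Pi_nw_0,
\]
is a globally Lipschitz differential equation in $\Pi_nL^2$, and it conserves $M$ and $\widetilde E$. The primitive of $\widetilde f$ satisfies $|\widetilde F(u)|\le Cu^2$. Hence $(w_n)$ is bounded in $L^\infty(0,\infty;H^{\frac\alpha2})$, and $(\partial_tw_n)$ is bounded in $L^\infty(0,\infty;H^{-3})$.

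By Ascoli's theorem, a subsequence converges in $L^2_{\rm loc}$, locally uniformly in time, and weakly in $H^{\frac\alpha2}$ for each $t$. The limit $w$ is bounded, because $\alpha>1$, and it is a weak solution with data $w_0$.

By Proposition~\ref{pr:virial}(i), $M(w(t))=M(w_0)=\lim M(w_n(t))$. Thus $w_n(t)\to w(t)$ in $L^2$, and $\int\widetilde F(w_n(t))\to\int\widetilde F(w(t))$. The energy inequality follows by weak lower semicontinuity. Finally, $w$ is continuous in $L^2$ and bounded in $H^{\frac\alpha2}$. By interpolation, it is continuous in $L^\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:cont}]
Let $0<a<b$. Suppose that $v\in H^{\frac\alpha2}$ satisfies $v\le a$, $M(v)=M_0$ and $E(v)\le0$. By \eqref{signs}, $\int|D^{\frac\alpha2}v|^2\le2M_0F(a)/a^2$. Hence, for a constant $B(a)$ independent of $v$,
\begin{equation}\label{apriori}
\|v\|_{L^\infty}\le B(a).
\end{equation}

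Let $u$ be an energy solution on $[0,t_0]$ with data $u_0$. We allow $t_0=0$, which takes care of existence. Choose $a_j\uparrow b$ strictly increasing, with $a_1>\sup_xu(t_0,x)$.

Assume that $u$ has been extended to $[0,t_{j-1}]$, with $\sup_xu(t_{j-1},x)<a_j$. Let $\widetilde f$ be a Lipschitz function equal to $f$ on $I_j=[-B(a_j)-1,a_j]$. We continue $u$ beyond $t_{j-1}$ by the solution of Lemma~\ref{le:exist} with data $u(t_{j-1})$. By \eqref{apriori} and continuity in $L^\infty$, its values remain in the interior of $I_j$ for a positive time.

As long as they remain in $I_j$, the extension is an energy solution of \eqref{eq}. By \eqref{life}, there is therefore a first time $t_j\in(t_{j-1},4M_0^2/|E_0|]$ at which it reaches an endpoint of $I_j$. The lower endpoint is excluded by \eqref{apriori}. Thus
\[
\sup_{x\in\R}u(t_j,x)=a_j .
\]
By induction, we obtain the required solution, with $T^\star=\lim t_j$. When $b=+\infty$, the last assertion follows from the embedding $H^{\frac\alpha2}\subset L^\infty$ and the conservation of the mass.
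\end{proof}

\end{document}
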